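# Fundamental groups of manifolds with good complexifications.

Claude

*Autonomous unpublished manuscript*

**Abstract:** A good complexification of a closed manifold $M$ is a smooth real affine variety $U$ with $U(\mathbb R)=M$, such that $U(\mathbb R)\to U(\mathbb C)$ is a homotopy equivalence. Totaro's question relating such manifolds to non-negative curvature predicts that $\pi_1(M)$ is virtually abelian. We prove this for the profinite completion of $\pi_1(M)$, in every dimension. It follows that a residually finite group is the fundamental group of such a manifold if and only if it is finitely generated and virtually abelian. Without assuming residual finiteness, we show that $\pi_1(M)$ has no non-elementary hyperbolic quotient. In particular, no closed negatively curved manifold has a good complexification.

## Introduction.

Let $M$ be a closed connected smooth manifold of dimension $n\ge1$. By the Nash–Tognoli theorem, $M$ is the set of real points of a smooth real affine variety $U$. As a rule, $U(\mathbb C)$ has much more topology than $M$. Following Totaro [To], one calls $U$ a *good complexification* of $M$ if the inclusion
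$$M=U(\mathbb R)~\subset~U(\mathbb C)$$
is a homotopy equivalence. The model example is a compact homogeneous space $K/L\subset K^{\mathbb C}/L^{\mathbb C}$, whose complexification is identified with its tangent bundle by the polar decomposition.

The known restrictions on such manifolds resemble those expected from non-negative curvature. Kulkarni [Ku] proved that $\chi(M)\ge0$, and Totaro proved that the odd Betti numbers vanish when $\chi(M)>0$. Totaro also constructed good complexifications of the non-negatively curved manifolds known at the time, and asked whether the two classes of manifolds coincide. In view of the Cheeger–Gromoll theorem [CG], this leads to the following problem.

*Is the fundamental group $\Gamma$ of a manifold with a good complexification virtually abelian?*

In dimension three the answer is yes, by work of Biswas and Mj [BM]. In arbitrary dimension, Biswas, Mj and Parameswaran [BMP] showed that a finite covering of $M$ fibres over a torus, with a fibre of zero virtual first Betti number, and gave applications in dimension at most five. Their theorem leaves undecided whether the fundamental group of the fibre is finite, or even whether its finite quotients have bounded order.

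Here we solve the problem for the profinite completion $\widehat\Gamma$, which is the algebraic fundamental group of $U(\mathbb C)$. We prove that *$\widehat\Gamma$ has an open subgroup isomorphic to $\widehat{\mathbb Z}^{\,b}$, with $b\le n$* (Proposition 4.3). So $\Gamma$ is virtually abelian as soon as it is residually finite. Among residually finite groups, good complexifications and non-negative curvature give exactly the same fundamental groups (Example 4.6). When $\Gamma$ is nilpotent, the index of the abelian subgroup is bounded by an explicit function of $n$.

A second argument reaches groups which may have no finite quotients. We prove that *every word hyperbolic quotient of $\Gamma$ is finite or virtually cyclic*, and that *a smooth compactification of $U(\mathbb C)$ has finite fundamental group* (Proposition 5.2 and Corollary 5.3). We do not prove that $\Gamma$ is always residually finite. That is precisely the part of the problem which remains open.

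Both arguments start from the fact that complex conjugation is homotopic to the identity. As in Totaro's work, this excludes holomorphic forms on compactified coverings of $U(\mathbb C)$. Hence every finite quotient of $\Gamma$ acts faithfully on a projective $n$-fold with $\chi(\mathcal O)=1$. We show that a finite $p$-group acting on such a variety has an orbit whose size is bounded in terms of $n$. For $p>n+1$ this is a fixed point theorem of Haution [Ha], applied to birational automorphisms by Xu [Xu]. For abelian $p$-groups, results of this type are in [Ha] and [KZ]. We need all primes, and our proof covers non-abelian groups as well. The Jordan theorem of [PS] does not apply, since our varieties are not known to be rationally connected. A theorem of Mann and Segal then leads from $p$-groups to $\widehat\Gamma$.

Section 1 fixes the notation and constructs the compactified coverings. Section 2 contains the vanishing theorem for holomorphic forms, and section 3 the bound on orbits of $p$-groups. In section 4 we treat residually finite quotients and give the examples. In section 5 we treat hyperbolic quotients.

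## 1. Preliminaries.

From now on $U$ denotes the set of complex points of a good complexification of $M$, with conjugation $\sigma$, and $\Gamma=\pi_1(M)=\pi_1(U)$. There is a deformation retraction of $U$ onto $M$, and $\sigma$ fixes $M$ pointwise. Hence $\sigma$ is homotopic to the identity relative to $M$.

Let $U'\to U$ be a connected covering. Lifting the homotopy, starting from the identity of $U'$, we obtain an antiholomorphic lift $\sigma'$ of $\sigma$. By uniqueness of lifts, the lifted homotopy commutes with all deck transformations. The map $\sigma'$ is an involution whose fixed point set is the preimage $M'$ of $M$. If the covering is finite, then $U'$ and $\sigma'$ are algebraic by the Riemann existence theorem. So *$U'$ is a good complexification of $M'$.*

Fix a smooth projective compactification $X$ of $U$, defined over $\mathbb R$, such that $X\setminus U$ is a simple normal crossing divisor. Small loops around its irreducible components define finitely many conjugacy classes in $\Gamma$, whose elements we call *meridians*. The quotient of $\Gamma$ by the subgroup they generate is $\pi_1(X)$.

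**Definition 1.1.** A quotient $\Lambda$ of $\Gamma$ is *finitely ramified* if every meridian has finite order in $\Lambda$.

Let $\Lambda$ be such a quotient, possibly infinite. Let $U_\Lambda\to U$ be the corresponding Galois covering and $\sigma_\Lambda$ the lift of $\sigma$. If $W\subset X$ is a small polydisc centred at a boundary point, then $\pi_1(W\cap U)$ is generated by commuting meridians, so it has finite image in $\Lambda$. Over $W\cap U$ the covering is therefore a disjoint union of finite coverings. Each of these extends uniquely to a normal finite branched covering of $W$. In this way $U_\Lambda$ extends to a normal complex space $X_\Lambda$, on which $\Lambda$ acts properly with quotient $X$. By uniqueness, $\sigma_\Lambda$ extends to $X_\Lambda$.

Apply canonical resolution of singularities [BiM] to $X_\Lambda$ and its boundary. It commutes with local isomorphisms, so it is $\Lambda$-equivariant. It consists of finitely many blow-ups, since $X$ is compact. We obtain a connected complex manifold $Y_\Lambda$ with the following properties.

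(a) $\Lambda$ acts on $Y_\Lambda$ faithfully, properly and cocompactly.

(b) $U_\Lambda$ is the complement of a normal crossing divisor in $Y_\Lambda$, and $\sigma_\Lambda$ extends to a bimeromorphic map from $Y_\Lambda$ to its conjugate manifold.

(c) $Y_\Lambda$ carries a $\Lambda$-invariant Kähler form $\kappa$.

(d) If $\Lambda$ is finite, then $Y_\Lambda$ is projective.

The form in (c) is given by the usual construction for finite maps and blow-ups. One takes a large multiple of the pull-back of a Kähler form on $X$, and corrects it by invariant local potentials on $X_\Lambda$ and by invariant curvature forms of the exceptional divisors. By cocompactness, the constants can be chosen uniformly.

Finally, set
$$t_j=\prod_{p\ \rm prime}p^{\lfloor j/(p-1)\rfloor},\qquad J(n)=t_n^{\,2^n}.\tag{1.1}$$
The integer $t_j$ is the denominator of the $j$-th Todd polynomial ([Hi], Lemma 1.7.3). Note that $t_j$ divides $t_n$ for $j\le n$, that $n!$ divides $t_n$, and that no prime $p>n+1$ divides $t_n$.

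## 2. Holomorphic forms on the coverings of $U$.

Let $\Lambda$ be a finitely ramified quotient of $\Gamma$, and let $\rho$ be a unitary representation of $\Lambda$ on a Hilbert space $\mathcal H$. An $\mathcal H$-valued form $\alpha$ on $Y_\Lambda$ is *equivariant* if $g^*\alpha=\rho(g)\alpha$ for all $g\in\Lambda$. For finite $\Lambda$, the next proposition follows from mixed Hodge theory, as in [To]. We give a direct proof, which allows $\mathcal H$ to be infinite-dimensional.

**Proposition 2.1.** *Let $q\ge1$. Every closed equivariant $\mathcal H$-valued form $\alpha$ of type $(q,0)$ on $Y_\Lambda$ is zero.*

**Proof.** Write $Y=Y_\Lambda$. The form $\alpha$ is holomorphic. By (b), the form $\sigma_\Lambda^*\alpha$ is defined and antiholomorphic outside an analytic subset of codimension two. By the Hartogs theorem it extends to $Y$. So
$$\omega=\alpha-\sigma_\Lambda^*\alpha$$
is a smooth closed equivariant form on $Y$. Since $\sigma_\Lambda$ is equivariantly homotopic to the identity of $U_\Lambda$, the form $\omega$ has an equivariant primitive on $U_\Lambda$.

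Let $\widehat Y\to Y$ be the real oriented blow-up of the boundary divisor, obtained by taking polar coordinates around each local branch. It is a manifold with corners, with interior $U_\Lambda$. The flow of an invariant inward pointing vector field gives a smooth equivariant map $r\colon\widehat Y\to U_\Lambda$, equivariantly homotopic to the identity of $\widehat Y$. This has two consequences. First, $\Lambda$ acts freely on $\widehat Y$, so $\widehat U=\widehat Y/\Lambda$ is a compact manifold with corners. Second, both $r^*\omega$ and $\omega-r^*\omega$ have smooth equivariant primitives on $\widehat Y$. Hence $\omega=d\beta$, where $\beta$ is equivariant and smooth up to the boundary.

Denote by $\{\cdot,\cdot\}$ the sesquilinear pairing obtained from the exterior product and the inner product of $\mathcal H$. The pairing of two equivariant forms descends to $\widehat U$. By Stokes' theorem,
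$$\int_{\widehat U}\{\alpha,\omega\}\wedge\kappa^{n-q}=(-1)^q\int_{\partial\widehat U}\{\alpha,\beta\}\wedge\kappa^{n-q}.\tag{2.1}$$
The form $\alpha\wedge\kappa^{n-q}$ has type $(n,n-q)$ on $Y$, so it restricts to zero on every complex hypersurface. Locally, each boundary face of $\widehat Y$ is mapped into a smooth hypersurface of $Y$. Hence the right hand side of (2.1) vanishes.

The form $\{\alpha,\sigma_\Lambda^*\alpha\}\wedge\kappa^{n-q}$ has type $(n+q,n-q)$, so it is zero. Therefore (2.1) reduces to
$$\int_{\widehat U}\{\alpha,\alpha\}\wedge\kappa^{n-q}=0.$$
The integrand is a non-zero constant multiple of $|\alpha|^2\kappa^n$, and so $\alpha=0$. $\square$

To a scalar form $\alpha$ on $Y_\Lambda$ we associate
$$\alpha^\sharp=\sum_{g\in\Lambda}(g^{-1})^*\alpha\otimes\delta_g.\tag{2.2}$$
If $\alpha$ is square integrable, this is an equivariant form with values in the regular representation $\ell^2(\Lambda)$.

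**Corollary 2.2.** *If $\Lambda$ is a finite quotient of $\Gamma$, then $\chi(Y_\Lambda,\mathcal O)=1$.*

**Proof.** A holomorphic form $\alpha$ on the projective manifold $Y_\Lambda$ is closed. Proposition 2.1, applied to $\alpha^\sharp$, gives $h^{q,0}=0$ for $q\ge1$. By Hodge symmetry, $h^{0,q}=0$ as well. $\square$

## 3. Actions of finite $p$-groups.

This section does not involve good complexifications. We filter equivariant sheaves by the dimension of their supports and compare their Euler characteristics, in the spirit of [ELW] and [Ha].

Let $B$ be a finite group acting, not necessarily faithfully, on an irreducible complex projective variety $Z$ of dimension $j\ge1$. By a *$B$-sheaf* we mean a $B$-equivariant coherent sheaf. Let
$$I(Z,B)\subset\mathbb Z$$
be the ideal generated by the Euler characteristics of the $B$-sheaves whose support is a proper subset of $Z$.

Let $k=\mathbb C(Z)$, and let $K\subset B$ be the kernel of the action. The generic fibre of a $B$-sheaf is a finite-dimensional $k$-vector space with a semilinear action of $B$. In other words, it is a module over the skew group algebra $k*B$, which is semisimple by Maschke's theorem.

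If two $B$-sheaves $F_1,F_2$ have isomorphic generic fibres, then
$$\chi(F_1)\equiv\chi(F_2)\mod I(Z,B).\tag{3.1}$$
Indeed, map both sheaves to the common generic fibre, with images $F_1'$ and $F_2'$. The kernels of these maps and the quotients $(F_1'+F_2')/F_i'$ are $B$-sheaves with proper support.

**Lemma 3.1.** *One has $t_j\,\chi(\mathcal O_Z)\in I(Z,B)$.*

**Proof.** Let $\pi\colon Z'\to Z$ be a $B/K$-equivariant projective resolution. Let $E$ be a tensor product of bundles $\Omega^s_{Z'}$, with $s\ge0$, and let $r$ be its rank. The generic fibre of $E$ is a semilinear representation of $B/K={\rm Gal}(k/k^B)$. By Galois descent it is isomorphic to $k^r$. The sheaves $R^i\pi_*E$ have proper support for $i>0$, so (3.1) gives
$$\chi(Z',E)\equiv r\,\chi(\mathcal O_Z)\mod I(Z,B).\tag{3.2}$$

For $1\le i\le j$, consider the virtual bundle
$$x_i=\sum_{s=0}^i(-1)^s\binom{j-s}{i-s}[\Omega^s_{Z'}].$$
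If $a_1,\dots,a_j$ are the Chern roots of $Z'$, then ${\rm ch}(x_i)$ is the $i$-th elementary symmetric function of the classes $1-e^{-a_l}$. So it equals $c_i(Z')$ plus terms of higher degree. When $i_1+\dots+i_m=j$, the Hirzebruch–Riemann–Roch theorem gives
$$\chi(Z',x_{i_1}\cdots x_{i_m})=c_{i_1}\cdots c_{i_m}[Z'].$$
The virtual bundle on the left has rank zero. By (3.2), all Chern numbers of $Z'$ lie in $I(Z,B)$. Now $t_j\chi(\mathcal O_{Z'})$ is an integral combination of Chern numbers, and $\chi(\mathcal O_{Z'})\equiv\chi(\mathcal O_Z)$ by (3.2). $\square$

**Lemma 3.2.** *Assume that $B$ is a $p$-group. Let $F$ be a torsion-free $B$-sheaf on $Z$ whose generic fibre $S$ is a simple $k*B$-module. Then $t_j\,\chi(F)^2\in I(Z,B)$.*

**Proof.** Let $\epsilon$ be the primitive central idempotent of $k*B$ which acts as the identity on $S$. Since $B/K$ acts faithfully on $k$, an element of $k*B$ commuting with $k$ lies in $k[K]$. The central idempotents of $k[K]=k\otimes_{\mathbb C}\mathbb C[K]$ lie in $\mathbb C[K]$. Hence $\epsilon\in\mathbb C[K]$, and $\epsilon$ is central in $\mathbb C[B]$.

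Among the irreducible complex representations of $B$ on which $\epsilon$ acts as the identity, choose one of least dimension, say $V$. The dimensions of these representations are powers of $p$, so they are all divisible by $\dim V$. Since $F$ embeds in its generic fibre, $\epsilon$ acts as the identity on $F$, and hence on every $H^i(Z,F)$. Therefore
$$\dim V\ \text{ divides }\ \chi(F).\tag{3.3}$$

The idempotent $\epsilon$ also acts as the identity on the generic fibre of the $B$-sheaf $V\otimes\mathcal O_Z$. That fibre is thus isomorphic to $S^m$, where $m\dim_kS=\dim V$. By (3.1),
$$m\,\chi(F)\equiv\dim V\cdot\chi(\mathcal O_Z)\mod I(Z,B).$$
Lemma 3.1 now gives $t_j\,m\,\chi(F)\in I(Z,B)$. By (3.3), $m$ divides $\chi(F)$, and the lemma follows. $\square$

**Proposition 3.3.** *Let $P$ be a finite $p$-group acting on a connected complex projective manifold $Y$ of dimension $n$, with $\chi(\mathcal O_Y)=1$.*

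(i) *There is a $P$-orbit whose cardinality divides $t_n^{\,2^n-1}$.*

(ii) *If the action is faithful, then $P$ has an abelian subgroup, generated by $n$ elements, whose index divides $J(n)$.*

**Proof.**

(i) For $0\le j\le n$, let $d_j\mathbb Z$, with $d_j>0$, be the ideal generated by the Euler characteristics of the $P$-sheaves on $Y$ with support of dimension at most $j$. Then $d_n=1$. Since the cardinalities of the orbits are powers of $p$, the least of them is $d_0$. We claim that
$$d_{j-1}\ \text{ divides }\ t_j\,d_j^2,\qquad 1\le j\le n.\tag{3.4}$$

Consider the integers
$$N=[P:B]\,\chi(Z,F),\tag{3.5}$$
where $Z\subset Y$ is an irreducible subvariety of dimension $j$, the group $B$ is its stabilizer in $P$, and $F$ is as in Lemma 3.2. We first show that they generate $d_j\mathbb Z$, together with $d_{j-1}$.

Let $E$ be a $P$-sheaf whose reduced support $W$ has dimension at most $j$. Filtering $E$ by the powers of the ideal of $W$, we may assume that $E$ is an $\mathcal O_W$-module. For each $j$-dimensional component $Z$ of $W$, let $E_Z$ be the quotient of $E|_Z$ by its torsion. The kernel and the cokernel of the equivariant map $E\to\bigoplus_ZE_Z$ have support of dimension less than $j$. The $P$-orbit of a component $Z$ contributes $[P:B]\chi(E_Z)$ to the Euler characteristic of the direct sum. A composition series of the generic fibre of $E_Z$ induces a filtration of $E_Z$ whose quotients are torsion-free, with simple generic fibres. So $\chi(E)$ is congruent modulo $d_{j-1}$ to a sum of integers of the form (3.5).

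Inducing sheaves from $B$ to $P$ shows that $[P:B]\,I(Z,B)\subset d_{j-1}\mathbb Z$. By Lemma 3.2, $d_{j-1}$ divides $t_jN^2$ for every $N$ in (3.5). Since $d_j^2$ is the greatest common divisor of $d_{j-1}^2$ and the numbers $N^2$, this proves (3.4).

Iterating (3.4), we find that $d_0$ divides $t_1t_2^2t_3^4\cdots t_n^{2^{n-1}}$, which in turn divides $t_n^{2^n-1}$.

(ii) Let $y$ be a point of an orbit as in (i). The action of the finite group $P_y$ is linearizable near $y$, and $Y$ is connected. So $P_y$ acts faithfully on $T_yY\cong\mathbb C^n$. Representations of $p$-groups are monomial. Hence, in a suitable basis, the diagonal elements of $P_y$ form a subgroup whose index divides $n!$. A finite group of diagonal $n\times n$ matrices is abelian and generated by $n$ elements. Since $n!$ divides $t_n$, the index of this subgroup in $P$ divides $J(n)$. $\square$

## 4. The residually finite case.

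We now return to $\Gamma=\pi_1(M)$ and combine the two preceding sections.

**Lemma 4.1.** *Let $Q$ be a finite nilpotent quotient of a subgroup of finite index in $\Gamma$. Then $Q$ has an abelian subgroup, generated by $n$ elements, whose index divides $J(n)$.*

**Proof.** Finite coverings of $M$ have good complexifications, so we may assume that $Q$ is a quotient of $\Gamma$. It acts faithfully on the projective manifold $Y_Q$. By Corollary 2.2, Proposition 3.3(ii) applies to each Sylow subgroup of $Q$. Since $Q$ is the direct product of its Sylow subgroups, the product of the resulting abelian subgroups has the required properties. $\square$

**Lemma 4.2.** *Let $\Lambda$ be a quotient of a subgroup of finite index in $\Gamma$. Assume that every non-trivial element of $\Lambda$ survives in some finite nilpotent quotient. Then $\Lambda$ has an abelian subgroup of index at most $J(n)$. This holds in particular if $\Lambda$ is nilpotent.*

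**Proof.** Being finitely generated, $\Lambda$ has only finitely many subgroups $\Lambda_1,\dots,\Lambda_s$ of index at most $J(n)$. Suppose that none of them is abelian, and choose a non-trivial commutator in each. Finite nilpotent groups are closed under products and subgroups, so there is a finite nilpotent quotient $Q$ of $\Lambda$ in which all these commutators survive. The preimage of the abelian subgroup of $Q$ given by Lemma 4.1 is one of the $\Lambda_i$. This is a contradiction. The last assertion holds because finitely generated nilpotent groups are residually finite. $\square$

To pass from nilpotent to arbitrary finite quotients, we use three results from group theory.

(G1) If every Sylow subgroup of a finite group is generated by $d$ elements, then the group is generated by $d+1$ elements ([Gu], [Lu]).

(G2) Let $\Lambda$ be finitely generated and residually finite. If there is an $r$ such that every subgroup of every finite quotient of $\Lambda$ is generated by $r$ elements, then $\Lambda$ is virtually soluble of finite rank ([MS], Theorem A).

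(G3) A finitely generated residually finite group which is virtually soluble of finite rank is linear over $\mathbb Q$. Indeed, such a group is virtually a torsion-free soluble minimax group (see [LR], Chapters 5 and 10).

**Proposition 4.3.** *Let $M$ be a closed connected $n$-manifold with a good complexification. Every residually finite quotient $\Lambda$ of $\Gamma=\pi_1(M)$ contains a subgroup of finite index isomorphic to $\mathbb Z^b$, with $b\le n$. In particular, $\widehat\Gamma$ has an open subgroup isomorphic to $\widehat{\mathbb Z}^{\,b}$, for some $b\le n$.*

**Proof.** Let $P$ be a $p$-subgroup of a finite quotient of $\Lambda$. It is a quotient of its preimage in $\Gamma$, which has finite index. By Lemma 4.1 and (1.1), it has an $n$-generated subgroup of index at most $p^{\,n2^n}$. Hence $P$ is generated by $n+n2^n$ elements, whatever $p$ is. By (G1), every subgroup of every finite quotient of $\Lambda$ is generated by $n+n2^n+1$ elements.

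By (G2) and (G3), the finitely generated group $\Lambda$ embeds in $GL_N(\mathbb Z[1/m])$ for some $N$ and $m$. Choose a prime $p$ not dividing $m$, and let $\Lambda'$ be the kernel of reduction modulo $p$ on $\Lambda$. It has finite index in $\Lambda$. Its reductions modulo the powers of $p$ are finite $p$-groups, and they separate its elements. By Lemma 4.2, $\Lambda'$ is virtually abelian. So $\Lambda$ contains some $\mathbb Z^b$ with finite index.

For a prime $\ell>n+1$, Lemma 4.1 shows that $(\mathbb Z/\ell)^b$ is generated by $n$ elements. Hence $b\le n$.

Finally, let $\Lambda$ be the quotient of $\Gamma$ by the intersection of all its subgroups of finite index. This group is residually finite, and $\widehat\Lambda=\widehat\Gamma$. $\square$

**Corollary 4.4.** *Let $M$ have a good complexification.*

(i) *If $\chi(M)\ne0$, then $\widehat\Gamma$ is finite.*

(ii) *If $M$ is aspherical and $\Gamma$ is residually finite, then $M$ is homotopy equivalent to a closed flat manifold.*

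**Proof.**

(i) If $\widehat\Gamma$ is infinite, then by Proposition 4.3 some finite covering $M'$ has $b_1(M')>0$. It has a good complexification, so $\chi(M')=0$ by [To], Theorem 1.1. Hence $\chi(M)=0$.

(ii) The group $\Gamma$ is finitely generated, torsion-free and virtually abelian. Such a group is a Bieberbach group. $\square$

The next corollary proves, for manifolds with a good complexification, the uniform bound which Fukaya and Yamaguchi conjectured in non-negative curvature (see [KPT]).

**Corollary 4.5.** *There is a constant $C(n)$ with the following property. If $M^n$ has a good complexification and a metric of non-negative sectional curvature, then $\Gamma$ has an abelian subgroup of index at most $C(n)$.*

**Proof.** By [KPT], the fundamental group of a closed non-negatively curved $n$-manifold has a nilpotent subgroup whose index is bounded in terms of $n$. Apply Lemma 4.2 to this subgroup. $\square$

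**Example 4.6.** *Virtually abelian groups.*

Every finitely generated virtually abelian group $\Gamma$ is the fundamental group of a manifold with a good complexification. The manifolds are those used by Wilking [Wi] in non-negative curvature.

Let $L\cong\mathbb Z^b$ be a normal subgroup of finite index in $\Gamma$, and set $F=\Gamma/L$. Since $H^2(F,L\otimes\mathbb R)=0$, the action of $L$ on $L\otimes\mathbb R$ by translations extends to an affine action of $\Gamma$. So $F$ acts on the torus $T=(L\otimes\mathbb R)/L$ by affine maps. Embed $F$ in some $SU(N)$, where it acts by left translations.

The diagonal action of $F$ on $G=T\times SU(N)$ extends to a free algebraic action on $G^{\mathbb C}$, commuting with the conjugation $\sigma$ which fixes $G$. Hence
$$U=G^{\mathbb C}/F$$
is a smooth affine variety defined over $\mathbb R$.

A real point of $U$ is represented by a point $x$ with $\sigma(x)=fx$ for some $f\in F$. If $g\in SL_N(\mathbb C)$ is the second component of $x$, this gives $f=(gg^*)^{-1}$. So $f$ is both unitary and positive definite, and $f=1$. Thus $U(\mathbb R)=G/F$.

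By the polar decomposition, $G\to G^{\mathbb C}$ is a homotopy equivalence. Since $F$ acts freely, so is $G/F\to U$. Finally, $G/F$ is the quotient of the simply connected manifold $(L\otimes\mathbb R)\times SU(N)$ by a free action of $\Gamma$.

Together with Proposition 4.3, this shows that *a residually finite group is the fundamental group of a closed manifold with a good complexification if and only if it is finitely generated and virtually abelian.*

**Remark 4.7.** The real structure enters Proposition 4.3 only through Corollary 2.2. So the same conclusion holds for every smooth connected complex quasi-projective variety whose connected finite étale coverings all have smooth compactifications with $\chi(\mathcal O)=1$.

## 5. The hyperbolic case.

In this section we study infinite quotients of $\Gamma$ directly, by index theory on $Y_\Lambda$. The use of the $L^2$-index theorem to restrict fundamental groups of Kähler manifolds goes back to [Gr] and [Ca]. The passage to a limit representation in the next lemma is modelled on [KS].

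Give $Y_\Lambda$ the complete invariant Kähler metric $\kappa$. Let
$$\mathcal D=\bar\partial+\bar\partial^*$$
be the Dolbeault operator on forms of type $(0,*)$, graded by the parity of the degree.

**Lemma 5.1.** *Let $\Lambda$ be a finitely ramified quotient of $\Gamma$.*

(i) *On $\Lambda$-invariant forms, $\mathcal D$ has index $1$.*

(ii) *If $\Lambda$ is infinite, then $\mathcal D$ has a bounded inverse on square integrable forms.*

**Proof.** The Laplacian is $\Delta=2\mathcal D^2$, and it commutes with complex conjugation of forms.

(i) Integration by parts on the compact orbifold $Y_\Lambda/\Lambda$ shows that invariant harmonic forms are closed. By Proposition 2.1 for the trivial representation, those of type $(0,q)$ vanish for $q\ge1$. For $q=0$ they are the constants.

(ii) Let $q\ge1$, and suppose that $0$ is in the $L^2$-spectrum of $\Delta$ on forms of type $(q,0)$. For each $m\ge1$, choose a form $\alpha_m$ of norm one in the spectral subspace of $[0,1/m]$. Then
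$$\|d\alpha_m\|^2\le1/m,\qquad\|\Delta^s\alpha_m\|\le1\quad\text{for all }s\ge0.$$

Consider the equivariant $\ell^2(\Lambda)$-valued forms $\alpha_m^\sharp$ defined in (2.2). Sum the interior elliptic estimates for $\alpha_m$ over the $\Lambda$-translates of a relatively compact open set. These translates have bounded overlap, so all local Sobolev norms of $\alpha_m^\sharp$ are bounded independently of $m$. By the Sobolev inequality, so are all local $C^s$-norms.

Let $\mathcal H$ be the Hilbert space ultrapower of $\ell^2(\Lambda)$ along a non-principal ultrafilter on $\mathbb N$. It is a unitary representation of $\Lambda$. Define an equivariant $\mathcal H$-valued form of type $(q,0)$ by
$$\alpha(y)=[(\alpha_m^\sharp(y))_m].$$
By Taylor's formula and the uniform bounds, $\alpha$ is smooth, and its derivatives are the classes of the derivatives of the $\alpha_m^\sharp$. The functions $|\alpha_m^\sharp|^2$ and $|d\alpha_m^\sharp|^2$ are bounded and equicontinuous on the compact space $Y_\Lambda/\Lambda$. So they converge uniformly along the ultrafilter, and
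$$\int_{Y_\Lambda/\Lambda}|\alpha|^2=\lim\|\alpha_m\|^2=1,\qquad\int_{Y_\Lambda/\Lambda}|d\alpha|^2=\lim\|d\alpha_m\|^2=0.$$
This contradicts Proposition 2.1. Hence $\Delta$ is invertible on forms of type $(q,0)$ and $(0,q)$, for all $q\ge1$.

The operator $\bar\partial$ commutes with $\Delta$. So the non-zero spectrum of $\Delta$ on functions is contained in its spectrum on $(0,1)$-forms, and is bounded away from zero. A square integrable harmonic function on a complete manifold is constant. Since $\Lambda$ is infinite, $Y_\Lambda$ has infinite volume, and such a function is zero. Thus $\Delta$ is invertible on functions too. $\square$

Let
$$\mu\colon K_0^\Lambda(\underline E\Lambda)\longrightarrow K_0(C_r^*\Lambda)$$
be the Baum–Connes assembly map [BCH]. An invariant graded Dirac operator on a manifold with a proper cocompact $\Lambda$-action defines a class $\xi\in K_0^\Lambda(\underline E\Lambda)$. We use two standard facts about this class.

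(K1) The class $\mu(\xi)$ is the $C_r^*\Lambda$-index of the operator. It vanishes if the operator is invertible on square integrable sections.

(K2) There is a homomorphism $K_0^\Lambda(\underline E\Lambda)\to\mathbb Z$ which sends $\xi$ to the index of the operator on invariant sections. It is the maximal assembly map followed by the trivial representation [Bu].

**Proposition 5.2.** *Let $M$ have a good complexification.*

(i) *The group $\pi_1(X)$ is finite.*

(ii) *Let $\Lambda$ be a finitely ramified quotient of $\Gamma$ for which $\mu\otimes\mathbb Q$ is injective. Then $\Lambda$ is finite.*

**Proof.**

(i) The quotient $\Lambda=\pi_1(X)$ is finitely ramified, and we may take for $Y_\Lambda$ the universal covering of $X$. By Atiyah's theorem [At], the $L^2$-index of $\mathcal D$ equals its index on $X$, which is $1$ by Lemma 5.1(i). So $\mathcal D$ has a non-zero $L^2$-kernel. By Lemma 5.1(ii), $\Lambda$ is finite.

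(ii) Let $\xi$ be the class of $\mathcal D$. By (K2) and Lemma 5.1(i), it has infinite order. If $\Lambda$ were infinite, then (K1) and Lemma 5.1(ii) would give $\mu(\xi)=0$, contrary to the assumption. $\square$

**Corollary 5.3.** *If $M$ has a good complexification, then every word hyperbolic quotient of $\pi_1(M)$ is finite or virtually cyclic. In particular, a closed manifold of dimension at least two which admits a map of non-zero degree to a closed negatively curved manifold has no good complexification.*

**Proof.** Let $g$ be an element of infinite order in a non-elementary hyperbolic group. By [Ol] and [De], for a suitable $m\ge1$ the quotient by the normal closure of $g^m$ is again non-elementary hyperbolic.

Suppose that $\Gamma$ has a non-elementary hyperbolic quotient. Apply this result successively to the images of the finitely many conjugacy classes of meridians, skipping those which already have finite order. We obtain an infinite hyperbolic quotient $\Lambda$ of $\Gamma$ which is finitely ramified. For hyperbolic groups the assembly map is an isomorphism [MY]. This contradicts Proposition 5.2(ii).

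For the last assertion, the image of the fundamental group under a map of non-zero degree has finite index. In our case it is therefore a non-elementary hyperbolic group. $\square$

**Remark 5.4.** Let $R$ be the intersection of all subgroups of finite index in $\Gamma$. By Proposition 4.3, the group $\Gamma/R$ is virtually abelian. So the problem of the introduction is reduced to deciding whether $R$ is always trivial. The argument of this section does not decide this, because it needs both meridians of finite order and the injectivity of the assembly map.

## References

[At] Atiyah M.F., *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque **32–33** (1976), 43–72.

[BCH] Baum P., Connes A., Higson N., *Classifying space for proper actions and K-theory of group C\*-algebras*, Contemp. Math. **167** (1994), 240–291.

[BiM] Bierstone E., Milman P., *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. **128** (1997), 207–302.

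[BM] Biswas I., Mj M., *Quasiprojective three-manifold groups and complexification of three-manifolds*, Int. Math. Res. Not. (2015); arXiv:1402.6418.

[BMP] Biswas I., Mj M., Parameswaran A.J., *A splitting theorem for good complexifications*, arXiv preprint, 2015.

[Bu] Bunke U., *Orbifold index and equivariant K-homology*, Math. Ann. **339** (2007), 175–194.

[Ca] Campana F., *Fundamental group and positivity of cotangent bundles of compact Kähler manifolds*, J. Algebraic Geom. **4** (1995), 487–502.

[CG] Cheeger J., Gromoll D., *The splitting theorem for manifolds of nonnegative Ricci curvature*, J. Diff. Geom. **6** (1971), 119–128.

[De] Delzant T., *Sous-groupes distingués et quotients des groupes hyperboliques*, Duke Math. J. **83** (1996), 661–682.

[ELW] Esnault H., Levine M., Wittenberg O., *Index of varieties over Henselian fields and Euler characteristics of coherent sheaves*, J. Algebraic Geom. **24** (2015), 693–718.

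[Gr] Gromov M., *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Diff. Geom. **33** (1991), 263–292.

[Gu] Guralnick R., *On the number of generators of a finite group*, Arch. Math. **53** (1989), 521–523.

[Ha] Haution O., *Fixed point theorems involving numerical invariants*, Compositio Math. **155** (2019), 260–288.

[Hi] Hirzebruch F., Topological methods in algebraic geometry, third edition, Springer Verlag, 1966.

[KPT] Kapovitch V., Petrunin A., Tuschmann W., *Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces*, Ann. of Math. **171** (2010), 343–373.

[KS] Korevaar N., Schoen R., *Global existence theorems for harmonic maps to non-locally compact spaces*, Comm. Anal. Geom. **5** (1997), 333–387.

[Ku] Kulkarni R.S., *On complexifications of differentiable manifolds*, Invent. Math. **44** (1978), 49–64.

[KZ] Kollár J., Zhuang Z., *Essential dimension of isogenies*, arXiv preprint, 2024.

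[LR] Lennox J.C., Robinson D.J.S., The theory of infinite soluble groups, Oxford University Press, 2004.

[Lu] Lucchini A., *A bound on the number of generators of a finite group*, Arch. Math. **53** (1989), 313–317.

[MS] Mann A., Segal D., *Uniform finiteness conditions in residually finite groups*, Proc. London Math. Soc. **61** (1990), 529–545.

[MY] Mineyev I., Yu G., *The Baum–Connes conjecture for hyperbolic groups*, Invent. Math. **149** (2002), 97–122.

[Ol] Olshanskii A.Yu., *On residualing homomorphisms and G-subgroups of hyperbolic groups*, Internat. J. Algebra Comput. **3** (1993), 365–409.

[PS] Prokhorov Yu., Shramov C., *Jordan property for Cremona groups*, Amer. J. Math. **138** (2016), 403–418.

[To] Totaro B., *Complexifications of nonnegatively curved manifolds*, J. Eur. Math. Soc. **5** (2003), 69–94.

[Wi] Wilking B., *On fundamental groups of manifolds of nonnegative curvature*, Differential Geom. Appl. **13** (2000), 129–165.

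[Xu] Xu J., *A remark on the rank of finite p-groups of birational automorphisms*, C. R. Math. Acad. Sci. Paris **358** (2020), 827–829.
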